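# Exponential Bounded-Depth Frege Lower Bounds for Semirandom CNFs via Noisy Evaluations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove exponential lower bounds for Frege systems of every constant depth on CNFs with random polarities. For every large constant $C$ there are 6-uniform hypergraphs with $n$ vertices and $Cn$ edges such that placing a random clause on each edge gives, w.h.p., an unsatisfiable formula whose depth-$k$ refutations have size $2^{n^{\Omega_k(1)}}$. Every assignment falsifies a constant fraction of these clauses. With larger constant width the bound extends to $n^{2-\gamma}$ clauses. It also gives a linear $\mathsf{NC}^0$ proof complexity generator of nearly quadratic stretch for bounded-depth Frege. The hypergraphs are products of expanders, and the case of uniformly random hypergraphs remains open.

The proof assigns no variable. It has two main ingredients.

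- *Noisy evaluations:* we represent the subformulas of a proof by almost commuting operators on the Hilbert space of a sum-of-squares pseudo-solution. Noise keeps these operators away from the region where the pseudo-solution is inconsistent.
- *A local switching argument:* we show that the noise almost never changes the value of a gate, while inspecting only polylogarithmically many gates at a time.

## 1 Introduction

Lower bounds for random formulas show that a proof system fails on typical inputs. They are known for resolution [CS88, BW01], polynomial calculus [AR01] and sum-of-squares [Gri01, Sch08]. For bounded-depth Frege, or $\mathsf{AC}^0$-Frege, much less is known.

Gryaznov and Talebanfard [GT24] proved that depth-$k$ refutations of random 3-CNFs need $n^{1+2^{-O(k)}}$ steps. Exponential bounds hold when the lines are DNFs of width $O(\sqrt{\log n})$ [Ale11, Car26]. Building on Braun [Bra26] and Pang [Pan26], Conneryd [Con26] proved a superpolynomial bound at depth two, even with modular gates, for random CNFs of unbounded width.

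**Almost satisfiable formulas.** The known exponential bounds for all constant depths concern the pigeonhole principle [KPW95, PBI93], Tseitin formulas [Ben02, Hås21] and their relatives. They rest on restrictions that fix all but a $o(1)$ fraction of the variables and falsify no axiom. Even the bound of [BBPRS04] for weaker pigeonhole principles needs $(1+o(1))n$ pigeons for $n$ holes.

A dense CNF of constant width with random polarities admits no such restriction, because every assignment falsifies a constant fraction of its clauses. This obstacle comes from the polarities and is present on every hypergraph of bounded degree.

**Semirandom formulas and generators.** In the *semirandom* model [Fei07, GKM22] the hypergraph is fixed and the polarities are uniformly random. A related notion is a *proof complexity generator* [ABRW04, Kra01]. This is a stretching map $g$ such that $g(x)=b$ is hard to refute for every $b$ outside its range.

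Generators built from parities are hard for resolution over DNFs of small logarithmic width [Raz15]. Khaniki [Kha22] obtained $\mathsf{AC}^0$-Frege bounds for certain Nisan–Wigderson formulas by a reduction to the pigeonhole lower bound. To our knowledge, no superpolynomial $\mathsf{AC}^0$-Frege bound was known for dense semirandom CNFs of constant width, or for a generator of constant locality and linear stretch.

### 1.1 Our contributions

Let $A\in\mathbb F_2^{m\times p}$ and $b\in\mathbb F_2^{m\times m}$. Let $X$ and $Y$ be matrices of variables, of dimensions $m\times p$ and $p\times m$. We study the linear system
$$L(A,b):\qquad XA^{\mathsf T}+AY=b .$$
It has $n=2mp$ variables and $m^2$ equations. If the rows of $A$ have weight at most $\Delta$, each equation has at most $2\Delta$ variables. We use the canonical CNF encoding, without extension variables.

**Theorem 1 (Main result).** *Fix a Frege system and constants $\Delta,c>0$. Let $A$ be the incidence matrix of an $(r,\Delta,c)$-boundary expander. For every $b$ and every $k$, any depth-$k$ refutation of $L(A,b)$ has size $2^{\Omega(r^{\epsilon_k})}$, where $\epsilon_k=2^{-O(k)}$.*

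The bound holds for every right-hand side and does not depend on the density $m^2/n$. This has two consequences.

**Corollary 2 (Semirandom CNFs).** *For every integer $C\ge45$ and infinitely many $n$, there is a 6-uniform hypergraph with $n$ vertices and $Cn$ edges with the following property. Place a clause with uniformly random polarities on each edge. Then w.h.p. the formula is unsatisfiable, no assignment satisfies more than a $63/64+1/\sqrt C$ fraction of its clauses, and every depth-$k$ Frege refutation has size $2^{\Omega(n^{\epsilon_k/2})}$.*

**Corollary 3 (Generators).** *For every $\gamma>0$ there is a constant $w$ such that, for infinitely many $n$, there is a linear map $g$ with $n$ inputs and at least $n^{2-\gamma}$ outputs with the following properties. Each output depends on $w$ inputs. For every $b$, depth-$k$ Frege refutations of $g(x)=b$ require size $2^{n^{\Omega_{k,\gamma}(1)}}$. The same bound holds for every CNF that consists of at most one width-$w$ clause on the variables of each output.*

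**Comparison with earlier techniques.** The system $L(A,b)$ comes from the hypergraph product of Tillich and Zémor [TZ14]; see [LTZ15] for products of expanders. Chain complexes were used for sum-of-squares lower bounds in [DFHT21, HL22]. The quadratic matrix equation $XY=b$ was used to build generators for algebraic systems in [GGRT26].

Our Hilbert space is that of Grigoriev and Schoenebeck [Gri01, Sch08]. Almost commuting operators were extracted from semidefinite programs by Coudron and Vidick [CV15]. Our counting argument is inspired by Razborov's proof of the switching lemma [Raz95]. The final search through the proof follows the game of Pudlák and Buss [PB95]. The new parts are the operators for gates of exponential fan-in and the local proof that they behave correctly.

**Limitations.** We do not resolve the problem for uniformly random 3-CNFs. Our proof uses the fact that the homogeneous system $L(A,0)$ has many solutions, and that a random sum of them can change each variable with small probability. The system of a dense uniformly random hypergraph has too few solutions for this.

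### 1.2 Organization of the paper

Section 2 contains the preliminaries. Section 3 defines noisy evaluations and states the lemmas. Section 4 proves the main results. Sections 5 and 6 prove the two analytic lemmas, and Appendix A constructs the Hilbert space.

## 2 Preliminaries

### 2.1 Frege systems

Formulas are built from variables and the constants $0,1$ using $\neg$ and binary $\vee$. A *Frege system* is a finite, sound and implicationally complete set of rule schemes. A *refutation* of a CNF derives $0$ from its clauses, and lines may be reused. The *size* of a refutation is its number of distinct subformulas.

The *disjuncts* of a disjunction are the formulas obtained by splitting it at $\vee$ for as long as possible. Variables and constants have depth $0$, and negation does not change depth. The depth of a disjunction is one more than the largest depth of a disjunct. Other standard conventions change depth by at most a constant factor.

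### 2.2 Boundary expanders

We view $A\in\mathbb F_2^{m\times p}$ as a bipartite graph. For a set $I$ of rows, $N(I)$ is the set of columns with a $1$ in some row of $I$. The *boundary* $\partial(I)$ is the set of columns with a $1$ in exactly one row of $I$.

The graph is an *$(r,\Delta,c)$-boundary expander* if all rows have weight at most $\Delta$ and $|\partial(I)|\ge c|I|$ whenever $|I|\le r$. In particular, any set of at most $r$ rows is linearly independent.

### 2.3 Shifts and noise

A *shift* is an element of $\mathbb F_2^{p\times p}\times\mathbb F_2^{\mathbb N}$. For a $p\times p$ matrix $D$, the inner product $\langle z,D\rangle$ uses only the first component of $z$. We write $|D|$ for the Hamming weight of $D$.

To sample the noise $\mathcal N(\tau)$, select each coordinate independently with probability $1-e^{-\tau}$. Give the selected coordinates uniform values and set the others to $0$. The sum of independent samples of $\mathcal N(\tau)$ and $\mathcal N(\tau')$ has law $\mathcal N(\tau+\tau')$. The second component of a shift only ensures that independent samples are almost surely distinct and non-zero.

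For shifts $z_1,z_2,\dots$ we write $z_I=\sum_{l\in I}z_l$.

## 3 Proof overview

We construct something that behaves like a random satisfying assignment as long as few subformulas are inspected. A binary search through a refutation inspects few subformulas and finds a contradiction.

### 3.1 The space of the pseudo-solution

For every $p\times p$ matrix $Z$, the substitution $(X,Y)\mapsto(X+AZ,\,Y+ZA^{\mathsf T})$ preserves all equations of $L(A,b)$. Expansion allows us to index short parities, modulo the equations, by the way they change under these substitutions.

**Lemma 4.** *Let $E=\lfloor cr/20\rfloor\ge2\Delta^2$. There is a set $\mathcal D\ni0$ of $p\times p$ matrices of weight at most $E$ with the following property. Let $\mathcal H$ be the complex Hilbert space with orthonormal basis $(e_D)_{D\in\mathcal D}$, and let $\mathcal H_a$ be the span of the $e_D$ with $|D|\le a$. Each variable $x$ has a Hermitian operator $\hat x$ on $\mathcal H$, of norm at most $1$, such that:*

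1. *There is a matrix $D_x$ of weight at most $\Delta$ such that $\hat xe_D$ is $\pm e_{D+D_x}$ or $0$ for every $D$.*
2. *$\hat x\hat y\xi=\hat y\hat x\xi$ for all variables $x,y$ and all $\xi\in\mathcal H_{E-2\Delta}$.*
3. *For each equation $(i,j)$, the vector $e_0$ lies in a subspace that is invariant under the operators of the variables of this equation. On this subspace they are commuting involutions with product $(-1)^{b_{ij}}$.*

This is the only property of $L(A,b)$ that we use.

A shift $z$ acts by the unitary $\sigma_ze_D=(-1)^{\langle z,D\rangle}e_D$, which fixes $e_0$. For an operator $B$ we write
$$B^z=\sigma_zB\sigma_z,\qquad \nabla_zB=B^z-B.$$

### 3.2 Noisy evaluations

A *network* with $d$ levels consists of *gates*. The gates of level $0$ are variables and the constant $0$. Each level $i\in[d]$ is a collection of binary trees. Their leaves are labelled by gates of lower levels or by negations of such gates. Their internal nodes are the gates of level $i$, and each is meant to compute the disjunction of its two children.

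Fix a network with at most $2^\lambda$ gates in which all trees have height at most $\lambda$. We take $\lambda$ to be an integer that is sufficiently large in terms of $\Delta$ and the Frege system. Set
$$t_i=\lambda^{3\cdot7^{d-i}},\qquad q=t_0,\qquad Q=q^5,\qquad \mu_i=q^{-13i},$$
and assume that
$$E\ge q^{80d}.\tag{1}$$
Let $\mathcal U_i$ be the noise $\mathcal N(\tau)$ with $\tau$ uniform in $[\mu_i,2\mu_i]$. Let $\nu_i$ be the sum of $q$ independent samples of $\mathcal U_i$.

Each gate $g$ will have a Hermitian operator $0\le G_g\le1$. For each shift $z$, the gate has an unlimited supply of *coins* $(g,z,j)$, $j\in\mathbb N$. The outcomes $0$ and $1$ of such a coin have the *measurement operators*
$$\cos(\pi G_g^z/2)\qquad\text{and}\qquad\sin(\pi G_g^z/2).$$

Consider a decision tree that queries coins, each at most once on a branch. A branch with successive measurement operators $K_1,\dots,K_j$ has the operator $K=K_j\cdots K_1$. Its *vector* is $Ke_0$ and its *probability* is $\|Ke_0\|^2$. The operators $K^*K$ of all branches sum to $1$, so these probabilities sum to $1$. The sum of $K^*K$ over the accepting branches is the *acceptance operator* of the tree. It lies between $0$ and $1$.

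A *reading* of $g$ at $z$ is the strict majority of a batch of $q$ coins $(g,z,j)$. We write $v_g(z)$ for the reading from the first $q$ coins. The value of a leaf is the value of its label, with $v_{\neg g}=1-v_g$. The acceptance operator of a reading is $\phi(G_g)^z$, where
$$\phi(x)=\Pr\big[\mathrm{Bin}(q,\sin^2(\pi x/2))>q/2\big].$$
For an internal node $h$ with children $h_1,h_2$, let $f_h(z)=v_{h_1}(z)\vee v_{h_2}(z)$.

**Definition 5 (Noisy evaluation).** Put $G_0=0$, and $G_x=(1-\hat x)/2$ for a variable $x$. For a gate $h$ of level $i\ge1$, let $F_h$ be the acceptance operator of the decision tree that reads both children at shift $0$ and outputs $f_h(0)$. Put
$$G_h=\mathop{\mathbb E}_{z\sim\nu_i}F_h^z .$$

### 3.3 Experiments

The operators $\hat x$ can fail to commute on basis vectors of weight close to $E$. The noise prevents short sequences of measurements from reaching these vectors.

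**Lemma 6.** *Let $K$ be a product of at most $10Q$ measurement operators, and let $K'$ be the product of the same operators in another order. Then $\|Ke_0-K'e_0\|\le2^{-Q^2}$.*

An *experiment* is a randomized decision tree that queries at most $Q$ coins. If it needs a coin again, it reuses the earlier outcome. A quantity is *negligible* if it is at most $2^{O(Q)-Q^2}$. We use the following rules.

- **(E1)** Adding one fixed shift to all queries of a decision tree does not change its probabilities. This holds because $\sigma_ze_0=e_0$.
- **(E2)** Up to a negligible error, the probability of an event does not depend on the experiment that decides it, and it is monotone under implication. To see this, run two decision trees one after the other in both orders and apply Lemma 6 to each branch. Hence a union bound over at most $2^Q$ events is valid, provided that the experiment identifies an event that occurs.
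- **(E3)** Suppose that a branch has vector $\psi$, and the experiment then runs procedures with acceptance operators $B_1,\dots,B_a$ on disjoint sets of new coins. The probability of taking this branch and having all procedures accept is $\langle\psi,B_1\cdots B_a\psi\rangle$, up to a negligible error. This follows by expanding both expressions into products of measurement operators and applying Lemma 6.

Negligible errors are absorbed by the other error terms below.

### 3.4 Correctness of the evaluation

We call two kinds of events *faults*. A gate $h$ has a *false alarm* at $y$ if $v_h(y)=1$ and $f_h(y)=0$. It *misses* a leaf $g$ of its subtree at $y$ if $v_g(y)=1$ and $v_h(y)=0$.

**Lemma 7 (Evaluation Lemma).** *Let $h$ be a gate of level $i\ge1$. Then $\Pr[v_h(0)\ne f_h(0)]\le2^{-t_i/2}$. The probability that $h$ misses any given leaf at $0$ is also at most $2^{-t_i/2}$.*

False alarms are the difficult case. A gate has exponentially many leaves, and the noise might turn one of them on. We show that a false alarm leads to many unlikely coincidences of the following kind.

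Given shifts $z_l$, a non-empty index set $J$ is *critical for $g$ at $y$* if
$$v_g(y+z_J)\ne v_g(y+z_{J\setminus\{l\}})\qquad\text{for every }l\in J.$$
If $v_g(y+z_I)\ne v_g(y)$, we can find a critical set $J\subseteq I$ with at most $|I|^2$ further readings. Start from $I$ and delete single elements for as long as the value stays different from $v_g(y)$. We call this *pruning*.

**Lemma 8.** *Assume that Lemma 7 holds for the levels below $i$. Let $t=t_i$, $M=t^6$ and $\varepsilon=1/(8q^2)$. Consider an experiment with at most $q^4$ queries that either fails or outputs a pair $(g,y)$. Here $g$ is a possibly negated gate of level below $i$, and $y$ belongs to a fixed set of at most $2^M$ shifts. Let $z_1,\dots,z_a\sim\nu_i$ be independent of each other and of the experiment, where $1\le a\le M$. Then*
$$\Pr\big[\text{success, and }[a]\text{ is critical for }g\text{ at }y\big]\le\varepsilon^a\Pr[\text{success}]+2^{-t^7/4}.$$

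## 4 Proofs of the main results

We first derive the results of Section 1.1 from the Evaluation Lemma, and then prove that lemma.

A *descent at $y$* starts from an internal node and repeatedly moves to the leftmost child with value $1$ at $y$. If the starting node or one of its children has value $1$, the descent reaches a leaf of value $1$ or finds a false alarm.

**Proof of Theorem 1.** Let $d=k+1$, $\epsilon_k=1/(240\,d\,7^d)$ and $\lambda=\lfloor E^{\epsilon_k}\rfloor$. Then (1) holds. We may assume that $\lambda$ is large, as otherwise the bound is trivial. Suppose that there is a depth-$k$ refutation of size $S$ with $3S^2\le2^\lambda$. We may assume that its lines are distinct.

We represent each subformula by a possibly negated gate. A disjunction of depth $i$ is represented by the root of a balanced tree of level $i$ whose leaves represent its distinct disjuncts. If there is only one distinct disjunct, we use it twice. On level $d$ we add a balanced tree whose leaves are the negations of the lines, in order. The network has at most $3S^2$ gates. Write $v(\varphi)$ for the value of the subformula $\varphi$ at shift $0$.

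We describe an experiment that finds a fault at $0$ with probability close to $1$. The last line has value $0$, so the root of the last tree has value $1$ unless there is a miss. Descend from the root. Unless we find a false alarm, we reach a line $\varphi$ with $v(\varphi)=0$. Every earlier line lies in a left subtree whose root was read as $0$. Read the premises of $\varphi$, if it has any. They all have value $1$, or we have found a miss.

If $\varphi$ is derived by a rule, read the instances of all subformulas of the rule scheme. If it is an initial clause, read all its subformulas. The values respect negation and the constants. The rule is sound. By Lemma 4(3) and (E2), the values of the variables of an initial clause satisfy it, except with negligible probability. So in both cases we find a subformula $\alpha\vee\beta$ with
$$v(\alpha\vee\beta)\ne v(\alpha)\vee v(\beta).$$
Descend from a formula of value $1$ among these three. We find either a false alarm or a disjunct of value $1$ that is missed on the other side of the inequality. Here a formula that is not a disjunction counts as its own only disjunct.

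The experiment makes $O(\lambda)$ readings. There are at most $2^{2\lambda+2}$ possible faults at $0$. By Lemma 7, each has probability at most $2^{-\lambda^3/2}$. This contradicts the union bound (E2). Therefore $3S^2>2^\lambda$. ∎

**Proof of Corollary 2.** Let $m=2Cp$. A random $m\times p$ matrix with three ones per row is w.h.p. an $(\Omega(p),3,c)$-boundary expander for a constant $c>0$ [CS88, BW01]. Fix such a matrix $A$, and take the variable sets of the equations of $L(A,b)$ as edges. There are $n=2mp$ vertices and $m^2=Cn$ edges, and $r=\Omega(\sqrt n)$.

A clause on the edge $(i,j)$ excludes one assignment to its six variables. It therefore belongs to the encoding of equation $(i,j)$ for a suitable $b_{ij}$. So for every choice of polarities the formula is a subset of some $L(A,b)$, and Theorem 1 applies.

The expected number of satisfying assignments is $2^n(63/64)^{Cn}=o(1)$. By Hoeffding's inequality, some assignment satisfies more than the stated fraction of clauses with probability at most $2^ne^{-2n}$. ∎

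**Proof of Corollary 3.** Fix an integer $a>2/\gamma$, and let $m=p^a$ and $\Delta=16a$. Choose the rows of $A$ independently and uniformly among the vectors of weight $\Delta$. For $j\le\sqrt p$, the probability that some $j$ rows have fewer than $3\Delta j/4$ neighbours is at most
$$p^{aj}\,2^{\Delta j}(2\Delta j/p)^{\Delta j/4}\le\big(O(p^{-a})\big)^j .$$
A set of $j$ rows with at least $3\Delta j/4$ neighbours has boundary at least $\Delta j/2$. Hence $A$ is w.h.p. a $(\sqrt p,\Delta,\Delta/2)$-boundary expander.

The map $g(X,Y)=XA^{\mathsf T}+AY$ has $n=2p^{a+1}$ inputs and, for large $p$, it has $p^{2a}\ge n^{2-\gamma}$ outputs. Both claims follow from Theorem 1 as above, with $w=2\Delta$. ∎

**Proof of Lemma 7.** We use induction on the level $i$, so Lemma 8 is available. Put
$$t=t_i,\qquad s=t^3,\qquad M=t^6,\qquad \zeta=2^{-t^7/4}.$$
Note that $\lambda^3\le t$ and $M\le q$. Throughout, $z_1,\dots,z_M$ are independent samples of $\nu_i$, and $h$ is a gate of level $i$. Whenever we apply Lemma 8 to some of these samples, we first fix the others.

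**Claim 9.** *Each of the following events has probability $2^{-\Omega(s)}$:*

- *(a) $v_h(0)=1$ and $f_h(z_l)=0$ for all $l\in[s]$;*
- *(b) $v_h(0)=0$ and $f_h(z_l)=1$ for at least $3s/4$ indices $l\in[s]$.*

*Proof.* Apply (E3) and average over the samples, using $\mathbb EF_h^{z_l}=G_h$. Up to a negligible error, the two probabilities are $\langle e_0,u(G_h)e_0\rangle$ for
$$u(x)=\phi(x)(1-x)^s\qquad\text{and}\qquad u(x)=(1-\phi(x))\Pr[\mathrm{Bin}(s,x)\ge3s/4].$$
Both functions are $2^{-\Omega(s)}$ on $[0,1]$. This follows from Hoeffding's inequality, by splitting the interval at $1/4$ for the first function and at $5/8$ for the second. ∎

**Claim 10.** *The gate $h$ misses a given leaf $g$ at $0$ with probability $2^{-\Omega(s)}$.*

*Proof.* Apply Lemma 8 repeatedly with $a=1$. It shows that $v_g(z_l)\ne v_g(0)$ holds for at least $s/4$ indices $l\in[s]$ with probability at most $2^s(\varepsilon^{s/4}+s\zeta)=2^{-\Omega(s)}$.

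Suppose that this does not happen and that $h$ misses $g$ at $0$. Let $h'$ be the child of $h$ on the path to $g$. Then either $h'$ misses $g$ at one of $z_1,\dots,z_s$, or the event of Claim 9(b) occurs. By (E1), the probabilities $\beta_h$ of a miss satisfy
$$\beta_h\le s\beta_{h'}+2^{-\Omega(s)},\qquad\beta_g=0.$$
Thus $\beta_h\le(s+1)^\lambda2^{-\Omega(s)}=2^{-\Omega(s)}$. ∎

Let $\alpha_h$ be the probability that $h$ has a false alarm at $0$. Let $\alpha'$ be the largest such probability among the internal nodes strictly below $h$ in its tree, or $0$ if there are none.

**Claim 11.** $\alpha_h\le\alpha_h/4+2^\lambda M\alpha'+2^{-t}$.

*Proof.* For $I\subseteq[M]$ let $y_I=z_{[M]}+z_I$. We will walk from $y_\varnothing$ towards $y_{[M]}=0$ by adding indices to $I$. Call $I$ *small* if $|I|\le t(\lambda+1)$.

An *accident* is one of the following events, at a node $h'$ of the subtree of $h$ and at a point $y$ that is either $0$ or $y_I$ for a small $I$:

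- a miss at $y$;
- a *dead end*, meaning that $v_{h'}(y)=1$ but $f_{h'}(y+z_l)=0$ for $s$ consecutive indices $l$. For $y=0$ these are consecutive in $[M]$, and for $y=y_I$ with $I$ small they are consecutive in $[M]\setminus I$.

There are $2^{O(t\lambda\log t)}$ possible accidents. By (E1) and Claims 9 and 10, each has probability $2^{-\Omega(t^3)}$. So their total probability is $2^{-\Omega(t^3)}$.

The following experiment first checks that $h$ has a false alarm at $0$. It stops as soon as it sees an accident.

*Witnesses.* Call $l\in[M]$ a *witness* if $f_h(z_l)=1$. If there is no dead end at $0$, there are at least $M/s>t(\lambda+1)$ witnesses. For each witness $l$, descend from $h$ at $z_l$ to a leaf $g_l$ with $v_{g_l}(z_l)=1$. Stop if one of these descents finds a false alarm. By (E1), this has probability at most $2^\lambda M\alpha'$.

*The walk.* Start with $I=\varnothing$ and with all indices untried. Round $j=1,2,\dots$ has three steps.

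1. Take the first witness $l\notin I$. If $v_{g_l}(y_I)=0$, stop and say that the witness is *lost*. Otherwise $v_h(y_I)=1$, unless there is a miss.
2. Start at $h'=h$. Try the untried indices $l\notin I$ in increasing order until $f_{h'}(y_I+z_l)=1$. *Accept* this index and add it to $I$. Replace $h'$ by its leftmost child with value $1$ at the new point $y_I$. Repeat until a leaf $g$ is reached. Unless there is a dead end, each move takes at most $s$ tries.
3. Now $v_g(y_I)=1$. Both children of $h$ have value $0$ at $0$, so $v_g(0)=0$ unless there is a miss. Since $0=y_I+z_{[M]\setminus I}$, pruning gives a set $J_j\subseteq[M]\setminus I$ that is critical for $g$ at $y_I$. Add $J_j$ to $I$.

The walk is *complete* once $|J_1|+\dots+|J_j|\ge t$. This takes at most $t$ rounds, and $I$ is small until the last addition. So step 1 always finds a witness. At most $t\lambda s$ indices are tried, so step 2 does not run out of indices. The experiment queries fewer than $q^4$ coins.

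It remains to bound the probability of a lost witness and the probability of a complete walk.

*Lost witnesses.* If $l$ is lost, then $g_l$ has different values at $z_l$ and at $y_I=z_l+z_{[M]\setminus(I\cup\{l\})}$. Pruning gives a set $J\not\ni l$ that is critical for $g_l$ at $z_l$.

Fix $l$ and $J$. Consider the experiment that checks the false alarm at $0$, descends at $z_l$ and outputs $(g_l,z_l)$. It does not use the samples indexed by $J$, and it succeeds with probability at most $\alpha_h$. Apply Lemma 8 and sum over $l$ and $J$. A witness is lost with probability at most
$$M\big((1+\varepsilon)^M-1\big)\alpha_h+M2^M\zeta\le\alpha_h/4+M2^M\zeta .$$

*Complete walks.* Fix a possible sequence $J_1,\dots,J_j$ of a complete walk. Let $J^*$ be its union, and let $u=|J^*|\ge t$. Define a *replay* with $j$ rounds, starting from $I=\varnothing$. In round $a$, the replay runs step 2 while skipping all indices of $J^*$, and fails if a move needs more than $s$ tries. It then checks that $J_a$ is critical for the leaf it has reached, at the current point $y_I$, and adds $J_a$ to $I$.

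If the walk produces this sequence, the replay passes all its checks. Indeed, no accepted index belongs to $J^*$. Skipping $J^*$ therefore removes only unsuccessful tries, and the replay accepts the same indices and reaches the same leaves as the walk.

By (E1), we may add $z_{[M]}$ to all queries of the replay, so that $y_I$ becomes $z_I$. The replay then makes no use of the samples indexed by $J_a$ before its $a$th check. Applying Lemma 8 to each check, we see that it passes all of them with probability at most $\varepsilon^u+t\zeta$.

There are at most $(2M)^u$ sequences with a union of size $u$. So the walk is complete with probability at most
$$\sum_{u=t}^M(2M)^u(\varepsilon^u+t\zeta)\le2^{-t-1}.$$
Here we used $2M\varepsilon\le1/(4q)$ and $M\log(2M)=o(t^7)$. Adding the bounds for all ways of stopping proves the claim. ∎

Claim 11 and induction on the height give
$$\alpha_h\le(2^{\lambda+2}M)^\lambda\,2^{-t}\le2^{-2t/3}.$$
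If $v_h(0)=0$ and $f_h(0)=1$, a descent finds a false alarm below $h$ or a leaf that $h$ misses. By Claim 10,
$$\Pr[v_h(0)\ne f_h(0)]\le2^\lambda\big(2^{-2t/3}+2^{-\Omega(s)}\big)\le2^{-t/2}.$$
Claim 10 also gives the second assertion of the lemma. ∎

## 5 Approximate commutation

In this section we prove Lemma 6. Let $P_a$ be the orthogonal projection onto $\mathcal H_a$, and set
$$\Lambda=Q^3,\qquad\eta=2^{-\Lambda},\qquad\rho=8\sqrt{E\Lambda}/\mu_d .$$
We have $\rho\ge\Delta$, and (1) gives $10q\Lambda\rho\le E$.

We first show that one gate increases the weight only a little, however complicated the gate is.

**Lemma 12.** *For every gate $g$, shift $z$ and number $a$, we have $\|(1-P_{a+\rho})G_g^zP_a\|\le\eta$.*

*Proof.* Shifts commute with the projections, so we may take $z=0$. For level $0$ the statement follows from Lemma 4(1). Every other $G_g$ is an average of operators $\mathbb E_{z\sim\mathcal N(\tau)}F^z$ with $\|F\|\le1$ and $\tau\ge\mu_d$. It suffices to consider one of these.

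Let $W$ be the set of coordinates selected by $\mathcal N(\tau)$. Each coordinate belongs to $W$ with probability $\omega=1-e^{-\tau}\ge\mu_d/2$. Let $F_W$ be the average of $F^z$ conditioned on $W$. Its $(D,D')$ entry vanishes unless $D$ and $D'$ agree on $W$. So $F_W$ commutes with the projection $T_W$ onto the span of those $e_D$ for which $D$ has more than $\omega(a+\rho/2)$ ones in $W$.

For unit vectors $\xi\in\mathcal H_a$ and $\xi'\perp\mathcal H_{a+\rho}$, it follows that
$$|\langle\xi',F_W\xi\rangle|\le\|T_W\xi\|+\|(1-T_W)\xi'\|.$$
Every $D\in\mathcal D$ has at most $E$ ones. By Hoeffding's inequality, the square of each term on the right has expectation at most $\exp(-\omega^2\rho^2/(2E))\le e^{-8\Lambda}$. Averaging over $W$ gives the bound $2e^{-4\Lambda}\le\eta$. ∎

We also need polynomial approximations. In the Taylor series of $\cos(\pi x/2)$ and of $\sin(\pi x/2)$, the absolute values of the coefficients, weighted by $2^{\text{degree}}$, sum to at most $e^\pi$. Consider a product of $l$ measurement operators, and truncate its expansion at total degree $\Lambda$ in the operators $G_g^z$. The result has coefficient sum $2^{O(l)}$ in absolute value. The truncation error is $2^{O(l)}\eta$ in operator norm.

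**Proof of Lemma 6.** Give the gates of level $0$ *rank* $0$. The rank of any other gate is one more than the largest rank of its children, where a leaf has the rank of its label. All ranks are at most $d\lambda\le q$.

Let $E_j=E-2(j+1)\Lambda\rho$. Let $\delta_j$ be the supremum of
$$\big\|[G_g^z,G_{g'}^{z'}]\,P_{E_j}\big\|$$
over all shifts and all pairs of gates whose ranks sum to at most $j$. By Lemma 4(1) we have $\hat x^z=\pm\hat x$. Hence $\delta_0=0$ by Lemma 4(2).

Suppose that $g$ has positive rank. The operator $F_g$ is a sum of at most $2^{2q}$ products of at most $4q$ measurement operators of its children. So, up to an error $2^{O(q)}\eta$, the operator $G_g^z$ is an average of polynomials in shifted operators of gates of smaller rank. These polynomials have degree at most $\Lambda$ and coefficient sum $2^{O(q)}$.

For one of their monomials $B_1\cdots B_l$ and for $B=G_{g'}^{z'}$, write
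$$[B_1\cdots B_l,B]=\sum_{a=1}^lB_1\cdots B_{a-1}\,[B_a,B]\,B_{a+1}\cdots B_l .$$
By Lemma 12, the product $B_{a+1}\cdots B_l$ sends a unit vector of $\mathcal H_{E_j}$ to within $\Lambda\eta$ of $\mathcal H_{E_{j-1}}$. Each summand therefore has norm at most $\delta_{j-1}+2\Lambda\eta$ on $\mathcal H_{E_j}$. This gives
$$\delta_j\le2^{O(q)}\Lambda^2(\delta_{j-1}+\eta),\qquad\text{and so}\qquad\delta_{2q}\le2^{O(q^2)}\eta .$$

Now truncate the expansions of $K$ and $K'$ at degree $\Lambda$. Their monomials correspond to each other and differ by at most $\Lambda^2$ exchanges of adjacent factors. The factors to the right of an exchange send $e_0$ to within $\Lambda\eta$ of $\mathcal H_{\Lambda\rho}$, and $\Lambda\rho\le E_{2q}$. So each exchange costs at most $\delta_{2q}+2\Lambda\eta$. The total error is $2^{O(Q)}\eta\le2^{-Q^2}$. ∎

## 6 Critical sets

In this section we prove Lemma 8. Let $z_1,z_2,\dots$ be independent samples of $\nu_i$, and let $\nabla_I$ be the composition of the maps $\nabla_{z_l}$ for $l\in I$. For an operator $B$ that depends on the samples, define
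$$\|B\|_*=\sup_{\|\xi\|=1}\big(\mathbb E\|B\xi\|^2\big)^{1/2}.$$
If $B$ is independent of the pair $(B',y)$, then conditioning on this pair gives
$$\|B^yB'\|_*\le\|B\|_*\|B'\|_* .\tag{2}$$
Put $\theta=q^{-11}$.

**Lemma 13.** *If $g$ has level below $i$ and $1\le a\le q$, then $\|\nabla_{[a]}G_g\|_*\le\theta^{a/2}$.*

*Proof.* For a variable $x$, the operator $\nabla_{[a]}G_x$ has norm at most $2^a$. It vanishes unless $\langle z_l,D_x\rangle=1$ for all $l$, which has probability at most $(\Delta q\mu_i)^a$. This suffices, since $4\Delta q\mu_i\le\theta$. The case of the constant gate is trivial.

Now let $g$ have level $j$, where $1\le j<i$. Let $f$ be a function from shifts to the unit ball of a Hilbert space, and let $u\sim\mathcal U_j$. We claim that
$$\mathop{\mathbb E}_{z\sim\nu_i}\big\|\mathbb E_u[f(u+z)-f(u)]\big\|^2\le\theta.\tag{3}$$
The distribution $\nu_i$ is a mixture of distributions $\mathcal N(\tau)$ with $\tau\le2q\mu_i$, so fix such a $\tau$. The left side of (3) is the squared norm of a mean plus a variance.

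The laws of $u+z$ and $u$ are at total variation distance at most $\tau/\mu_j$. So the mean has norm at most $2\tau/\mu_j$.

For the variance, write $u$ as a sum of $\lfloor\mu_j/\tau\rfloor$ independent samples of $\mathcal N(\tau)$ and an independent remainder. Together with $z$, this gives at least $\mu_j/\tau$ samples that enter $f(u+z)$ symmetrically. The centred conditional expectations of $f(u+z)$, given each one of these samples, are orthogonal and have equal norms. By Bessel's inequality, the variance is at most $\tau/\mu_j$.

The two terms sum to at most $2\tau/\mu_j\le4q^{-12}$, which proves (3).

Let $\mathcal TB=\mathbb E_uB^u$. Then $G_g=\mathcal T^qF_g$, and $\mathcal T$ commutes with every $\nabla_z$. Define
$$B_0=\mathcal T^{q-a}F_g,\qquad B_l=\nabla_{z_l}\mathcal TB_{l-1},$$
so that $B_a=\nabla_{[a]}G_g$. For a unit vector $\xi$, regard $f(y)=B_{l-1}^y\xi$ as an element of the Hilbert space of $\mathcal H$-valued functions of $z_1,\dots,z_{l-1}$. Its norm is at most $\|B_{l-1}\|_*$ for every $y$. By (3), $\|B_l\|_*\le\sqrt\theta\,\|B_{l-1}\|_*$. Since $\|B_0\|\le1$, the lemma follows. ∎

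**Lemma 14.** *Under the same assumptions, the operator $R=\phi(G_g)$ satisfies $\|\nabla_{[a]}R\|_*\le(20q^3\sqrt\theta)^a$.*

*Proof.* The function $\phi$ is a polynomial of degree at most $q$ in $\cos\pi x$, with values in $[0,1]$. Hence $\phi(x)=\sum_{|j|\le q}\phi_je^{\mathrm i\pi jx}$ with $|\phi_j|\le1$.

Fix a real $\kappa$ with $|\kappa|\ge1$, and approximate $e^{\mathrm i\kappa G_g}$ by $(1+\mathrm i\kappa G_g/N)^N$. We use the product rule
$$\nabla_z(BB')=(\nabla_zB)B'+B^z\nabla_zB'.$$
It expresses $\nabla_{[a]}$ of the $N$-fold product as a sum over all assignments of the $a$ differences to the $N$ factors. In each term, a factor is shifted only by samples assigned to factors on its right, so (2) applies.

At most $\binom Nlj^a\big|_{j=l}=\binom Nl\,l^a$ assignments use exactly $l$ factors. By Lemma 13, each of them contributes at most $(1+o(1))(|\kappa|/N)^l\theta^{a/2}$. Letting $N\to\infty$ gives
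$$\|\nabla_{[a]}e^{\mathrm i\kappa G_g}\|_*\le\theta^{a/2}\sum_{l=1}^a\frac{l^a|\kappa|^l}{l!}\le2\big(a|\kappa|\sqrt\theta\big)^a.$$
Summing over $\kappa=\pi j$ with $0<|j|\le q$ proves the lemma. ∎

**Proof of Lemma 8.** Negating $g$ does not affect criticality, so assume that $g$ is a gate. Put $y_0=y+z_{[a]}$ and $y_l=y_0+z_l$. The indicator that $[a]$ is critical equals
$$\prod_{l=1}^a\big(v_g(y_0)-v_g(y_l)\big)^2 .$$
Replace each of the $4a$ occurrences of a reading in this product by a reading from a new batch of coins. The product remains in $[-1,1]$.

Two readings of a fixed gate of level below $i$, at a fixed shift, disagree with probability at most $2\cdot2^{-t^7/2}$, up to a negligible error. For positive levels this follows from Lemma 7, which applies equally to every batch, and from $t_{i-1}=t^7$. For level $0$ the readings agree by Lemma 4(3). There are at most $2^{\lambda+M}$ pairs $(g,y)$. So the replacement changes the expectation by at most $16M\,2^{\lambda+M}2^{-t^7/2}$, which is less than $2^{-t^7/4}/2$.

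Write $R=\phi(G_g)$ and $R_l=R^{y_l}$. By (E3) and Lemma 6, a successful branch with vector $\psi$ now contributes
$$\mathbb E\,\Big\|\prod_{l=1}^a(R_0-R_l)\,\psi\Big\|^2,$$
up to a negligible error. For every $I\subseteq[a]$ and $l\notin I$ we have the identity
$$R_0-R_l=\sum_{I':\ l\in I'\subseteq[a]\setminus I}(\nabla_{I'}R)^{y+z_I}.\tag{4}$$
It follows by expanding both terms on the left with $B^{z_J}=\sum_{I'\subseteq J}\nabla_{I'}B$.

Start with $I=\varnothing$. Take the least $l\notin I$, move its factor to the right of the other remaining factors, and expand it by (4). In the term indexed by $I'$, move the factors indexed by $I'\setminus\{l\}$ to the far left and discard them. This is allowed because they have norm at most $1$. Continue with $I\cup I'$ in place of $I$.

By Lemma 6, all reorderings have negligible total cost. We obtain
$$\Big\|\prod_{l=1}^a(R_0-R_l)\psi\Big\|\le\sum_{(I_1,\dots,I_j)}\Big\|(\nabla_{I_j}R)^{y+z_{I_1\cup\dots\cup I_{j-1}}}\cdots(\nabla_{I_1}R)^y\psi\Big\|+\text{negligible},$$
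where the sum is over the at most $a^a\le q^a$ ordered partitions of $[a]$.

The vector $\psi$ and the pair $(g,y)$ do not depend on the samples. By (2) and Lemma 14, the contribution of the branch is at most
$$(20q^4\sqrt\theta)^{2a}\|\psi\|^2=(400q^{-3})^a\|\psi\|^2\le\varepsilon^a\|\psi\|^2,$$
up to a negligible error. The values $\|\psi\|^2$ of the successful branches sum to $\Pr[\text{success}]$, and the lemma follows. ∎

## 7 Conclusion

We proved exponential $\mathsf{AC}^0$-Frege lower bounds for constant-width CNFs with random polarities, which no assignment comes close to satisfying. The argument applies to any linear system that has operators as in Lemma 4.

The main open problem is to pass from products of expanders to uniformly random hypergraphs. This would need a substitute for the shifts $\sigma_z$ that does not come from exact symmetries of the system. It would also be interesting to reduce the width in Corollary 2 to three, and to improve $\epsilon_k$ to $\Omega(1/k)$.

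## References

- [ABRW04] M. Alekhnovich, E. Ben-Sasson, A. Razborov, A. Wigderson. Pseudorandom generators in propositional proof complexity. *SIAM J. Comput.*, 2004.
- [Ale11] M. Alekhnovich. Lower bounds for $k$-DNF resolution on random 3-CNFs. *Comput. Complexity*, 2011.
- [AR01] M. Alekhnovich, A. Razborov. Lower bounds for polynomial calculus: non-binomial case. FOCS 2001.
- [BBPRS04] J. Buresh-Oppenheim, P. Beame, T. Pitassi, R. Raz, A. Sabharwal. Bounded-depth Frege lower bounds for weaker pigeonhole principles. *SIAM J. Comput.*, 2004.
- [Ben02] E. Ben-Sasson. Hard examples for the bounded depth Frege proof system. *Comput. Complexity*, 2002.
- [Bra26] K. Braun. An exponential lower bound for the bit pigeonhole principle in resolution over parities. arXiv:2609.23015.
- [BW01] E. Ben-Sasson, A. Wigderson. Short proofs are narrow—resolution made simple. *J. ACM*, 2001.
- [Car26] G. Carenini. Random 3-CNF formulas are hard for $k$-DNF resolution up to $k=O(\sqrt{\log n})$. ECCC TR26-158.
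- [Con26] J. Conneryd. Random $(\log n)$-CNF formulas are hard for depth-2 Frege with modular gates. arXiv:2610.40397.
- [CS88] V. Chvátal, E. Szemerédi. Many hard examples for resolution. *J. ACM*, 1988.
- [CV15] M. Coudron, T. Vidick. Interactive proofs with approximately commuting provers. ICALP 2015.
- [DFHT21] I. Dinur, Y. Filmus, P. Harsha, M. Tulsiani. Explicit SoS lower bounds from high-dimensional expanders. ITCS 2021.
- [Fei07] U. Feige. Refuting smoothed 3CNF formulas. FOCS 2007.
- [GGRT26] M. Garlík, S. Gryaznov, H. Ren, I. Tzameret. The weak rank principle: lower bounds and applications. arXiv:2608.08760.
- [GKM22] V. Guruswami, P. Kothari, P. Manohar. Algorithms and certificates for Boolean CSP refutation: smoothed is no harder than random. STOC 2022.
- [Gri01] D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. *Theoret. Comput. Sci.*, 2001.
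- [GT24] S. Gryaznov, N. Talebanfard. Bounded-depth Frege lower bounds for random 3-CNFs via deterministic restrictions. arXiv:2403.02275.
- [Hås21] J. Håstad. On small-depth Frege proofs for Tseitin for grids. *J. ACM*, 2021.
- [HL22] M. Hopkins, T.-C. Lin. Explicit lower bounds against $\Omega(n)$-rounds of sum-of-squares. FOCS 2022.
- [Kha22] E. Khaniki. Nisan–Wigderson generators in proof complexity: new lower bounds. ECCC TR22-023.
- [KPW95] J. Krajíček, P. Pudlák, A. Woods. An exponential lower bound to the size of bounded depth Frege proofs of the pigeonhole principle. *Random Structures Algorithms*, 1995.
- [Kra01] J. Krajíček. On the weak pigeonhole principle. *Fund. Math.*, 2001.
- [LTZ15] A. Leverrier, J.-P. Tillich, G. Zémor. Quantum expander codes. FOCS 2015.
- [Pan26] S. Pang. A degree–size relation for resolution over polynomials. arXiv:2610.00837.
- [PB95] P. Pudlák, S. Buss. How to lie without being (easily) convicted and the lengths of proofs in propositional calculus. CSL 1994, published 1995.
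- [PBI93] T. Pitassi, P. Beame, R. Impagliazzo. Exponential lower bounds for the pigeonhole principle. *Comput. Complexity*, 1993.
- [Raz95] A. Razborov. Bounded arithmetic and lower bounds in Boolean complexity. *Feasible Mathematics II*, 1995.
- [Raz15] A. Razborov. Pseudorandom generators hard for $k$-DNF resolution and polynomial calculus resolution. *Ann. of Math.*, 2015.
- [Sch08] G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. FOCS 2008.
- [TZ14] J.-P. Tillich, G. Zémor. Quantum LDPC codes with positive rate and minimum distance proportional to the square root of the blocklength. *IEEE Trans. Inform. Theory*, 2014.

## Appendix A. Products of expanders

We identify the linear form $\langle U,X\rangle+\langle V,Y\rangle$ with the pair $w=(U,V)$. Let $\operatorname{ind}(w)\subseteq[m]$ consist of the indices of the non-zero rows of $U$ and of the non-zero columns of $V$.

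Define $D(w)=A^{\mathsf T}U+VA$. The substitution of Section 3.1 adds $\langle D(w),Z\rangle$ to $w$. For a single variable $x$, the matrix $D_x=D(x)$ has weight at most $\Delta$.

For $T\in\mathbb F_2^{m\times m}$, the sum of the equations selected by $T$ has left side $w_T=(TA,A^{\mathsf T}T)$ and right side $\langle T,b\rangle$. Note that $D(w_T)=0$.

**Lemma 15.** *Suppose that $\operatorname{ind}(w)\subseteq I$ and $|I|\le r$.*

1. *If $D(w)=0$, then $w=w_T$ for a unique $T$ supported on $I\times I$.*
2. *There is a form $w'$ with $D(w')=D(w)$ and $|\operatorname{ind}(w')|\le2|D(w)|/c$.*

*Proof.* Delete the rows of $A$ outside $I$. The remaining rows are independent, so $AB=1$ for some matrix $B$.

(1) We have $A^{\mathsf T}U=VA$. Put $T=UB$. Then $A^{\mathsf T}T=VAB=V$. Also $U=B^{\mathsf T}A^{\mathsf T}U=B^{\mathsf T}VA$, so $T=B^{\mathsf T}V$ and $TA=U$. The matrix $T$ is unique because $T=(TA)B$.

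(2) We use the closure construction of [AR01]. Let $J\subseteq[p]$ consist of the indices of the non-zero rows and columns of $D(w)$, so that $|J|\le2|D(w)|$. Let $K$ be the union of all subsets of $I$ whose boundary lies in $J$. Then $\partial(K)\subseteq J$, and hence $|K|\le|J|/c$.

Put $J'=J\cup N(K)$. Every non-empty $K'\subseteq I\setminus K$ has a boundary element outside $J'$, since otherwise $\partial(K\cup K')\subseteq J$. So the rows of $A$ indexed by $I\setminus K$ are independent modulo the vectors supported on $J'$.

There is therefore a $p\times p$ matrix $\Phi$ whose action on row vectors fixes every vector supported on $J'$ and sends those rows to zero. Let $\Theta$ be the diagonal projection onto $K$. Then $A\Phi=\Theta A$. The form $w'=(\Theta U\Phi,\ \Phi^{\mathsf T}V\Theta)$ satisfies $\operatorname{ind}(w')\subseteq K$ and
$$D(w')=\Phi^{\mathsf T}(A^{\mathsf T}U+VA)\Phi=D(w).\qquad∎$$

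**Proof of Lemma 4.** Call a form *short* if $|\operatorname{ind}(w)|\le r/5$ and $|D(w)|\le E$. Let $\mathcal D$ be the set of matrices $D(w)$ of short forms. By Lemma 15(2), for each $D\in\mathcal D$ we can fix a form $w_D$ with $D(w_D)=D$ and $|\operatorname{ind}(w_D)|\le r/10$. For $D=0$ we take the zero form. The assumption on $E$ gives $r\ge20$. So adding two variables to $w_D$ keeps its index set within size $r/5$.

Let $w$ be short, with $D(w)=D$. Use Lemma 15(1), with $I=\operatorname{ind}(w)\cup\operatorname{ind}(w_D)$, to write $w+w_D=w_T$. Define
$$[w]=(-1)^{\langle T,b\rangle}e_D .$$
Suppose that $w$ and $w'$ are short and $w+w'=w_T$, where $T$ is supported on $I\times I$ for some $I$ with $|I|\le2r/5$. Then
$$[w]=(-1)^{\langle T,b\rangle}[w'].\tag{5}$$
This follows from uniqueness in Lemma 15(1), applied to the union of $I$ with the index sets of $w$, $w'$ and $w_D$. That union has size at most $r$.

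Define $\hat xe_D=[w_D+x]$ if $|D+D_x|\le E$, and $\hat xe_D=0$ otherwise. Item 1 is immediate. By (5), we have $\hat x[w]=[w+x]$ whenever both forms are short. In particular, $\hat x$ exchanges $[w_D]$ and $[w_D+x]$ when both are defined. So $\hat x$ is Hermitian and has norm at most $1$.

If $|D|\le E-2\Delta$, then $\hat x\hat ye_D=[w_D+x+y]=\hat y\hat xe_D$. This is item 2.

For item 3, take the span of the vectors $[w]$, where $w$ ranges over all sums of variables of equation $(i,j)$. These forms are short, because their index sets lie in $\{i,j\}$ and $|D(w)|\le2\Delta^2$. The span contains $e_0$, and the operators of these variables act on it as commuting involutions. Their product is $(-1)^{b_{ij}}$ by (5), applied to the matrix $T$ with a single $1$ in position $(i,j)$. ∎
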